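\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}
\title{Scattering in the critical space for the defocusing wave equation with $3<p<5$: nonradial data and explicit bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We prove global well-posedness and scattering for the defocusing wave equation on $\R^{1+3}$, for every $3<p<5$, when the data are nonradial, arbitrarily large in the critical Sobolev space, and have a fraction of one angular derivative in that space. For radial data of critical norm $A$ we show that the scattering size is $O(A+A^{(p+1)/4})$.

\section{Introduction}
We consider real-valued solutions on $\R^{1+3}$ of
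\begin{equation}\label{nlw}
u_{tt}-\Delta u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad (u,u_t)|_{t=0}=f=(u_0,u_1),
\end{equation}
where $3<p<5$. Set
\begin{equation}
\alpha=\frac{2}{p-1},\qquad s_c=\frac32-\alpha,\qquad \kappa=2\alpha-1=\frac{5-p}{p-1},\qquad q=2(p-1).
\end{equation}
The scaling $u\mapsto\lambda^\alpha u(\lambda t,\lambda x)$ preserves the equation, the norm of $\HH=\dot H^{s_c}\times\dot H^{s_c-1}$, and the scattering size $\|u\|_{L^q_{t,x}}$.

It is conjectured that every $f\in\HH$ gives a global solution that scatters. No conserved quantity controls the $\HH$ norm. Dodson \cite{D2} proved the conjecture for radial data. His bound on the scattering size comes from compactness, and he asked for a quantitative one. This paper addresses both the symmetry assumption and the bound.

For every $f\in\HH$, the map $O\mapsto f\circ O$ is continuous from $SO(3)$ to $\HH$, and it is constant exactly when $f$ is radial. We show that H\"older continuity of this map is enough for scattering. For $0<\delta\le1$, let $\HH^\delta$ be the space defined by the scale invariant norm
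\begin{equation}
\|f\|_{\HH^\delta}=\|f\|_{\HH}+\sup_{O\in SO(3),\,O\neq I}\frac{\|f\circ O-f\|_{\HH}}{|O-I|^\delta}.
\end{equation}

\begin{theorem}\label{main}
Let $3<p<5$ and $\max\{\frac23,\frac2{p-1}\}<\delta\le1$. For every $f\in\HH^\delta$, the solution of $(\ref{nlw})$ is global and scatters in $\HH$ in both time directions. Moreover, there is a function $C_{p,\delta}:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{unif}
\|u\|_{L^q_{t,x}(\R\times\R^3)}\le C_{p,\delta}(\|f\|_{\HH^\delta}).
\end{equation}
\end{theorem}
In particular, the theorem applies for every $3<p<5$ when $f$ and $(x\times\nabla)f$ lie in $\HH$. For radial data the bound can be made explicit.

\begin{theorem}\label{radial}
Let $3<p<5$. If $f\in\HH$ is radial and $A=\|f\|_{\HH}$, then
\begin{equation}\label{poly}
\|u\|_{L^q_{t,x}(\R\times\R^3)}\lesssim_p A+A^{\frac{p+1}{4}}.
\end{equation}
\end{theorem}

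\noindent\textbf{Remark:} The exponent $\frac{p+1}4$ lies between $1$ and $\frac32$, and it cannot be replaced by a number less than $1$. Indeed, take $f=(A\varphi,0)$ with $\varphi=1$ on the unit ball. In the cone $|x|\le 1-|t|$, the solution is a periodic function of $t$ with amplitude $A$.\medskip

\noindent\textbf{Remark:} The full conjecture corresponds to $\delta=0$ and is not proved here. Also, the bound $(\ref{unif})$ is not explicit for nonradial data.\medskip

We recall the closest earlier work. The radial theorem is also known for $p=3$ \cite{D1}, in higher dimensions \cite{D4}, and with an inverse-square potential \cite{DL}. For radial data and the conformal power, \cite{D3} gives a polynomial bound in terms of a stronger, $L^1$-based, critical Besov norm. If the $\HH$ norm of a solution is assumed to stay bounded, then scattering was proved by Shen \cite{Sh1} for radial data and by Dodson, Lawrie, Mendelson, and Murphy \cite{DLMM} in general. The unconditional nonradial scattering theorems of \cite{Str}, \cite{GV}, \cite{Y}, and \cite{Sh4} require finite energy together with a spatial weight. The data in Theorem \ref{main} need not even have locally finite energy. In the linear theory, angular regularity is a familiar substitute for radial symmetry, see \cite{St}.

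We take the local theory as known. Write $\vec u=(u,u_t)$ and
\begin{equation}
\|u\|_Y=\sup_t\|\vec u(t)\|_{\HH}+\big\||\nabla|^{s_c-\frac12}(\partial_t^2-\Delta)u\big\|_{L^{4/3}_{t,x}}.
\end{equation}
This norm is invariant under scaling and time translation. By Strichartz estimates it controls $L^q_{t,x}$, and also $L_t^{p-1}L_x^{3(p-1)}$ when $p\ge4$.

\begin{theorem}[Local theory]\label{local}
(i) Each $f\in\HH$ gives a unique maximal solution $u$. If its $L^q_{t,x}$ norm on the maximal interval is finite, then $u$ is global and scatters. If $f_n\to f$ in $\HH$ and the corresponding solutions $u_n$ are global, then this norm is at most $\liminf\|u_n\|_{L^q_{t,x}}$.

(ii) If $f$ and $f'$ are small in $\HH$, then the solutions are global and $\|u-u'\|_Y\lesssim\|f-f'\|_{\HH}$.

(iii) Data in $C_0^\infty$ give global $C^2$ solutions with $\vec u\in C_t(H^4\times H^3)$. Two such solutions agree outside the domain of influence of the set where their data differ.
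\end{theorem}
\emph{Proof:} For (i) and (ii) see \cite{LS}, \cite{Sh1}, and Section 2 of \cite{DLMM}. For (iii) see \cite{J}; regularity persists because $F\in C^3$. $\Box$\medskip

As in \cite{D2}, we write $u=v+w$, where $w$ carries the rough part of the data, and estimate an energy of $v$. The dangerous error is $F'(v)w$ times a derivative of $v$. Oh and Pocovnicu \cite{OP} treated such a term by integrating by parts. The same device appears in \cite{SX} and \cite{La}, where the H\"older exponent $1-\alpha=\frac{p-3}{p-1}$ arises as a threshold, and in \cite{D2}. Here we integrate the frequency $N$ part of $w$ by parts only on the set where $|v|>N^\alpha$. We then use the flux of $v$ through light cones to gain a power of $N|x|$.

For Theorem \ref{main} the multiplier is the dilation field $t\partial_t+r\partial_r$, which also underlies the hyperbolic energy of \cite{Sh2} and \cite{D2}. The main point is that the error is bounded by a small multiple of the energy of $v$, however large that energy is. No angular regularity of $v$ beyond this energy is used or propagated.

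For Theorem \ref{radial} the multiplier is $r^\kappa(\partial_t+\partial_r)$. Multipliers of this type come from Dafermos and Rodnianski \cite{DR}, and were applied to finite energy solutions of $(\ref{nlw})$ in \cite{Y} and, in the form of weighted inward energy, in \cite{Sh3}. We move each incoming frequency $N$ from $w$ into $v$ when it reaches the radius $K/N$. The cost of doing so at all frequencies together is only $K^\kappa A^2$.\medskip

Section two treats the radial case, where the method is simplest. Section three contains the estimates on the small solution $w$, and section four the energy estimate for $v$. Global well-posedness and scattering follow in section five, and $(\ref{unif})$ in section six.

Throughout, $x=r\omega$ with $\omega\in S^2$, $L_\pm=\partial_t\pm\partial_r$, and $N$, $R$, $\ell$ are powers of two. Constants may depend on $p$ and $\delta$. We often use
\[
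\alpha(p-1)=2,\qquad \alpha(p+1)=3+\kappa,\qquad \alpha(p-3)=2(1-\alpha),\qquad \alpha(5-p)=2\kappa.
\]

\section{Radial case}
Both proofs use the splitting $F'=\phi_N+\Phi_N'$, where
\begin{equation}\label{split}
\phi_N(y)=F'(y)1_{|y|\le N^\alpha},\qquad \Phi_N(y)=\operatorname{sgn}(y)\,(|y|^p-N^{\alpha p})_+.
\end{equation}
Since $p>3$,
\begin{equation}\label{amp}
|\phi_N(y)|\lesssim N^{1-\alpha}|y|^{\frac{p+1}2},\qquad |\Phi_N(y)|+|y\Phi_N'(y)|\lesssim|y|^p1_{|y|>N^\alpha}\le N^{-\alpha}|y|^{p+1}.
\end{equation}
Summing a geometric series,
\begin{equation}\label{ampsum}
\sum_N N^\alpha\big(|\Phi_N(y)|+|y\Phi_N'(y)|\big)\lesssim|y|^{p+1}.
\end{equation}

\noindent\emph{Proof of Theorem \ref{radial}:} By Theorem \ref{local} and time reversal, it suffices to consider $t\ge0$ and radial $f\in C_0^\infty$ with $\|f\|_{\HH}\le A$, where $A\ge1$. The free wave with data $f$ is $r^{-1}(g(t+r)-g(t-r))$, where
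\[
g(y)=\frac12\,y\,u_0(|y|)+\frac12\int_{-\infty}^y z\,u_1(|z|)\,dz.
\]
Here $g\in C_0^\infty(\R)$ and $\|g\|_{\dot H^{s_c}(\R)}\lesssim A$. By Bernstein's inequality, its Littlewood--Paley pieces satisfy
\begin{equation}\label{gN}
\|g_N\|_{L^\beta}+N^{-1}\|g_N'\|_{L^\beta}\lesssim c_NN^{\alpha-1-\frac1\beta}\quad(2\le\beta\le\infty),\qquad\sum_Nc_N^2\lesssim A^2.
\end{equation}

Let $K=C_0A^{p-1}$, with $C_0$ a large constant. Fix a smooth function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$, and put $\eta_N(r)=\eta(Nr/K)$. Define
\begin{equation}
w_N=r^{-1}\eta_N(r)g_N(t+r),\qquad w=\sum_Nw_N,\qquad v=u-w,\qquad\psi=rv.
\end{equation}
The function $w$ is smooth, and
\begin{equation}\label{psieq}
L_+L_-\psi+rF(u)=G:=\sum_N\big(\eta_N''(r)g_N(t+r)+2\eta_N'(r)g_N'(t+r)\big).
\end{equation}
We use the scale invariant quantities
\[
V=r^\alpha v,\qquad W=r^\alpha w,\qquad D=r^\alpha L_+\psi,\qquad d\sigma=r^{-2}\,dr\,dt.
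\]
Multiplying $(\ref{psieq})$ by $r^\kappa L_+\psi$ gives
\begin{equation}\label{radid}
\begin{aligned}
L_-\Big(\frac{D^2}{2r}\Big)+L_+\Big(\frac{|V|^{p+1}}{(p+1)r}\Big)&+\frac1{r^2}\Big(\frac\kappa2D^2+\frac{p-1-\kappa}{p+1}|V|^{p+1}\Big)\\
&=r^\kappa G\,L_+\psi-\frac{D}{r^2}\big(F(V+W)-F(V)\big).
\end{aligned}
\end{equation}
Fix $T>0$, let $\Gamma=\{t,r\ge0,\ t+r\le T\}$, and define the finite quantity
\[
Z=\iint_\Gamma(D^2+|V|^{p+1})\,d\sigma+\sup_a\int_{\Gamma\cap\{t-r=a\}}D^2\,\frac{dr}r+\sup_b\int_{\Gamma\cap\{t+r=b\}}|V|^{p+1}\frac{dr}r.
\]
Integrate $(\ref{radid})$ over $\Omega=\Gamma\cap\{t-r\le a,\ t+r\le b\}$. The axis contributes nothing, and the future boundary contributes nonnegative terms. Hence
\begin{equation}\label{Zrad}
Z\lesssim Z_0+\iint_\Gamma r^\kappa|G\,L_+\psi|\,dr\,dt+\sup_\Omega\Big|\iint_\Omega D\big(F(V+W)-F(V)\big)\,d\sigma\Big|,
\end{equation}
where $Z_0=\int_0^\infty(D^2+|V|^{p+1})(0,r)\frac{dr}r$.

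\medskip
We first estimate $Z_0$. At $t=0$,
\[
L_+\psi=\sum_N\big(2(1-\eta_N)g_N'-\eta_N'g_N\big).
\]
The $N$-th term is supported in $r\le2K/N$ and has $L^2(dr)$ norm $O(c_NN^{\kappa/2})$. By Schur's test,
\[
\int_0^\infty r^\kappa|L_+\psi|^2dr\lesssim\sum_R\Big(\sum_{NR\le4K}c_N(NR)^{\kappa/2}\Big)^2\lesssim K^\kappa A^2.
\]
Also $\psi(0,r)=\sum_N(g_N(r)-g_N(-r)-\eta_N(r)g_N(r))$, so
\begin{equation}\label{V0}
|V(0,r)|\lesssim\sum_Nc_N\min\{(Nr)^\alpha,(Nr)^{\alpha-1}\}.
\end{equation}
The right side is $O(A)$ in both $L^\infty$ and $L^{p+1}(dr/r)$. Therefore $Z_0\lesssim K^\kappa A^2+A^{p+1}$.

The $N$-th term of $G$ is supported where $r\sim K/N$, and is bounded by a constant times $\frac NK(N|g_N|+|g_N'|)$. Thus $\iint r^{\kappa+1}G^2\,dr\,dt\lesssim K^\kappa A^2$. The second term in $(\ref{Zrad})$ is therefore $O(K^{\kappa/2}AZ^{1/2})$.

\medskip
It remains to treat the nonlinear term. For $R\le r<2R$ put $H(t,r)=H_R(t+r)$, where
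\[
H_R=\sum_{NR\ge K/2}\big(N^{1-\alpha}|g_N|+N^{-\alpha}|g_N'|\big).
\]
Then $|W|\lesssim H$. For $2\le\beta\le2p$, $(\ref{gN})$ gives
\[
\sum_RR^{-1}\|H_R\|_{L^\beta}^\beta\lesssim\sum_R\Big(\sum_{NR\ge K/2}c_N(NR)^{-1/\beta}\Big)^\beta\lesssim\frac{A^\beta}K.
\]
Integrating first along the lines $t+r=b$, we conclude that
\begin{equation}\label{Hest}
\iint_\Gamma H^\beta d\sigma\lesssim\frac{A^\beta}K,\qquad\iint_\Gamma|V|^{p+1}H^\beta d\sigma\lesssim\frac{A^\beta}KZ.
\end{equation}
Since $p<5$, Taylor's theorem gives
\[
|F(V+W)-F(V)-F'(V)W|\lesssim|V|^{p-2}W^2+|W|^p\lesssim|V|^{\frac{p+1}2}H^{\frac{p-1}2}+H^p.
\]
By $(\ref{Hest})$ and Cauchy--Schwarz, the contribution of this remainder is
\[
O\big((A^{p-1}/K)^{1/2}Z+A^pK^{-1/2}Z^{1/2}\big).
\]

The part that is linear in $w$ is
\[
\sum_N\iint_\Omega r^{\kappa+1}(L_+\psi)\,\big(\phi_N(v)+\Phi_N'(v)\big)\,w_N\,dr\,dt.
\]
By $(\ref{amp})$, the terms with $\phi_N$ are bounded by a constant times $\iint_\Gamma|D||V|^{\frac{p+1}2}H\,d\sigma$. In the other terms use $L_+\psi=rL_+v+v$ to write the integrand as
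\[
r^{\kappa+1}\eta_Ng_N\,L_+(\Phi_N(v))+r^\kappa\eta_Ng_N\,v\Phi_N'(v),
\]
and integrate by parts. On the support of $\eta_N$ we have $r^{-1}+|\eta_N'|\lesssim N$. So by $(\ref{amp})$, the interior terms are bounded by a constant times $\iint_\Gamma|V|^{p+1}H\,d\sigma$. By $(\ref{Hest})$, both of these integrals are $O(AK^{-1/2}Z)$. The boundary terms lie on $t=0$ and on a line where $t+r$ is constant. Since $|w_N|\lesssim AK^{-1}N^\alpha$, $(\ref{ampsum})$ shows that they are $O(AK^{-1}(Z+Z_0))$.

\medskip
Now $A^2\le A^{p-1}$ and $K^\kappa A^2=C_0^\kappa A^{7-p}\le C_0^\kappa A^{p+1}$. Collecting the estimates,
\[
Z\lesssim C_0^\kappa A^{p+1}+C_0^{\kappa/2}A^{\frac{p+1}2}Z^{1/2}+C_0^{-1/2}Z.
\]
Fixing $C_0$ large gives $Z\lesssim A^{p+1}$, uniformly in $T$.

Finally, integrate $L_+\psi$ along a line $t-r=a$, starting from the axis or from $t=0$. Cauchy--Schwarz and $(\ref{V0})$ give $|\psi|\lesssim(Z^{1/2}+A)r^{1-\alpha}$. Thus $|V|\lesssim A^{\frac{p+1}2}$ on $\Gamma$. Since $\alpha q=4$ and $q=(p+1)+(p-3)$,
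\[
\iint_\Gamma|u|^qr^2\,dr\,dt=\iint_\Gamma|V+W|^qd\sigma\lesssim A^{\frac{(p+1)(p-3)}2}Z+A^q\lesssim A^{\frac{(p+1)q}4}.
\]
Letting $T\to\infty$ proves $(\ref{poly})$. $\Box$

\section{Scattering: Estimates on the small solution}
From now on no symmetry is assumed. In this section and the next, $\max\{\frac23,\alpha\}<\delta<1$, and $w$ satisfies
\begin{equation}\label{hyp}
\|w\|_Y\le\epsilon,\qquad\|w\circ O-w\|_Y\le\epsilon|O-I|^\delta\quad\text{for all }O\in SO(3).
\end{equation}
Let $w_N=P_Nw$ be the Littlewood--Paley pieces of $w$ in $x$, and let $\mathcal A_R=\{(t,x):R/2<r\le R\}$. For a function $m\ge0$ on $\R^{1+3}$ define
\begin{equation}
[m]_\pm=\sup_t\int m(t,x)\,dx+\sup_c\int m(c\mp|x|,x)\,dx.
\end{equation}
Thus $[m]_\pm$ controls the integrals of $m$ over time slices and over the cones $t\pm r=c$.

\begin{theorem}\label{wthm}
If $(\ref{hyp})$ holds, then
\begin{equation}\label{wa}
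\|w_N\|_{L^\infty_{t,x}}+N^{-1}\|\nabla_{t,x}w_N\|_{L^\infty_{t,x}}\lesssim\epsilon N^\alpha,
\end{equation}
\begin{equation}\label{wc}
|w|\le a_RR^{-\alpha}\ \text{ on }\mathcal A_R,\qquad\text{where }\sum_Ra_R^2\lesssim\epsilon^2.
\end{equation}
If $\Lambda=NR\ge1$, then
\begin{equation}\label{wb}
\|w_N\|_{L^2_tL^\infty_x(r\le R)}+N^{-1}\|\nabla_{t,x}w_N\|_{L^2_tL^\infty_x(r\le R)}\lesssim\epsilon N^{\kappa/2}\Lambda.
\end{equation}
Moreover, there are $\gamma=\gamma(\delta)>0$ and a decomposition $w_N=w_N^++w_N^-$ such that, for $\Lambda\geq 1$ and every $m\ge0$,
\begin{equation}\label{wd}
N\|m^{1/2}w_N^\pm\|_{L^2(\mathcal A_R)}+\|m^{1/2}L_\pm w_N\|_{L^2(\mathcal A_R)}\lesssim\epsilon N^\alpha R^{-1/2}\Lambda^{-\gamma}[m]_\pm^{1/2}.
\end{equation}
\end{theorem}

We first consider free waves.

\begin{lemma}\label{free}
Let $h$ be a free wave with frequency $|\xi|\sim N$ and $\|\nabla_{t,x}h\|_{L^2_x}\le1$, and let $\Lambda=NR\ge1$. Then
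\begin{equation}\label{f1}
\|\nabla_{t,x}h\|_{L^2_tL^\infty_x(r\le R)}+N\|h\|_{L^2_tL^\infty_x(r\le R)}\lesssim N\log^{1/2}(2+\Lambda).
\end{equation}
If $h$ contains only spherical harmonics of degree less than $2\ell$, where $\ell\geq1$, then
\begin{equation}\label{f2}
\|m^{1/2}L_\pm h\|_{L^2(\mathcal A_R)}\lesssim\frac N\Lambda\Big(\ell+\frac{\ell^2}{\Lambda^{1/2}}+\log^{1/2}(2+\Lambda)\Big)[m]_\pm^{1/2}.
\end{equation}
\end{lemma}
\emph{Proof:} The kernel of $e^{it|\nabla|}$, smoothly localized to frequency $N$, is $O(N^3(1+N|t|)^{-1})$. It is $O(N^3(1+N|t|)^{-2})$ when $|x|\le|t|/2$. Its supremum over $|x|\le2R$ therefore has $L^1_t$ norm $O(N^2\log(2+\Lambda))$. A $TT^*$ argument gives $(\ref{f1})$.

For $(\ref{f2})$, let $\zeta=L_\pm(rh)$. Then
\[
L_\pm h=r^{-1}\zeta\mp r^{-1}h,\qquad L_\mp\zeta=r^{-1}\Delta_\omega h.
\]
The term $r^{-1}h$ is handled by $(\ref{f1})$. The local energy estimate $\|e^{it|\nabla|}\varphi\|_{L^2_{t,x}(r\le R)}\lesssim R^{1/2}\|\varphi\|_{L^2}$ shows that, in the norm of $L^2(\mathcal A_R;dt\,dr\,d\omega)$,
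\[
\|\zeta\|\lesssim R^{1/2},\qquad\|L_\mp\zeta\|\lesssim\ell^2N^{-1}R^{-3/2}.
\]
The field $L_\mp$ is tangent to the cones $t\pm r=c$. Apply Bernstein's inequality on $S^2$, and then the one dimensional Sobolev inequality along $L_\mp$ to the $L^2(S^2)$-valued function $\zeta$. This gives
\[
\int_{\R}\ \sup_{\mathcal A_R\cap\{t\pm r=c\}}|\zeta|^2\,dc\lesssim\ell^2\big(R^{-1}\|\zeta\|^2+\|\zeta\|\,\|L_\mp\zeta\|\big)\lesssim\ell^2\Big(1+\frac{\ell^2}\Lambda\Big).
\]
Integrating $m\,r^{-2}\zeta^2$ over each cone and then in $c$ proves $(\ref{f2})$. $\Box$\medskip

\noindent\emph{Proof of Theorem \ref{wthm}:} The bound $(\ref{wa})$ is Bernstein's inequality.

For $\ell\ge2$ let $\Pi_\ell$ project onto spherical harmonics of degree $\ell\le k<2\ell$, and let $\Pi_1$ project onto degrees $0$ and $1$. Write $\Pi_{\ge\ell}=\sum_{\ell'\ge\ell}\Pi_{\ell'}$. For $\ell\ge2$, let $M_\ell$ be the average over all rotations through the angle $\theta=\pi/\ell$. By Schur's lemma and the character formula, $M_\ell$ acts in degree $k$ as the scalar
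\[
\frac{\sin((2k+1)\theta/2)}{(2k+1)\sin(\theta/2)},
\]
whose modulus is at most $\frac12$ when $k\ge\ell$. Put $w^\ell=w-M_\ell w$ for $\ell\geq2$, and $w^1=w$. Then
\begin{equation}\label{ang}
\Pi_{\ge\ell}w=T_\ell w^\ell,\qquad\|w^\ell\|_Y\lesssim\epsilon\ell^{-\delta}.
\end{equation}
Here $T_\ell$ is a function of $\Delta_\omega$ with norm at most $2$ on $\HH$. It commutes with $P_N$ and with the free flow.

By Strichartz estimates and the Littlewood--Paley inequality in $L^{4/3}$,
\[
\sum_N\sup_t\|P_N\vec z(t)\|_{\HH}^2\lesssim\|z\|_Y^2
\]
for any $z$. Hence $\|\Pi_\ell w_N(t)\|_{L^2}\le c_{N,\ell}\,\ell^{-\delta}N^{-s_c}$, with $\sum_Nc_{N,\ell}^2\lesssim\epsilon^2$ for each $\ell$. Now use Bernstein's inequality on $\R^3$, or else Bernstein's inequality on $S^2$ together with
\[
r^2\|\varphi(r\,\cdot)\|_{L^2(S^2)}^2\lesssim\|\varphi\|_{L^2}\|\nabla\varphi\|_{L^2}.
\]
On $\mathcal A_R$ this gives
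\[
R^\alpha|\Pi_\ell w_N|\lesssim c_{N,\ell}\,\ell^{-\delta}(NR)^\alpha\min\Big\{1,\frac\ell{NR}\Big\}.
\]
By Schur's test, the sum in $N$ of the right side is square summable in $R$, with norm $O(\epsilon\ell^{\alpha-\delta})$. Since $\delta>\alpha$, summing in $\ell$ proves $(\ref{wc})$.

The other two bounds follow from a transfer principle. Let $\mathcal T(t)$ be linear maps from $\HH$ to a Banach space, and suppose that $\|\mathcal T(t)\vec h(t)\|_{L^2_t}\le C_1\|\vec h(0)\|_{\HH}$ for all free waves $h$. Then $\|\mathcal T(t)\vec z(t)\|_{L^2_t}\lesssim C_1\|z\|_Y$ for all $z$. This follows from Duhamel's formula, the dual $L^4_{t,x}$ Strichartz estimate, and the Christ--Kiselev lemma \cite{CK}, which applies because $\frac43<2$.

At frequency $N$, the energy norm is comparable to $N^{\kappa/2}$ times the $\HH$ norm. So $(\ref{f1})$ transfers to $(\ref{wb})$.

Next choose $\ell_0\sim\Lambda^{3/4}$ with $\ell_0\geq1$. Using $(\ref{ang})$, transfer $(\ref{f2})$ to $\Pi_\ell w_N$ for each $\ell<\ell_0$, and transfer $(\ref{f1})$ to $\Pi_{\ge\ell_0}w_N$. This gives
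\[
\begin{aligned}
\|m^{1/2}L_\pm w_N\|_{L^2(\mathcal A_R)}&\lesssim\epsilon N^{1+\frac\kappa2}\Big(\sum_{\ell<\ell_0}\Big(\frac{\ell^{1-\delta}}\Lambda+\frac{\ell^{2-\delta}}{\Lambda^{3/2}}\Big)+\ell_0^{-\delta}\Big)\log^{1/2}(2+\Lambda)\,[m]_\pm^{1/2}\\
&\lesssim\epsilon N^\alpha R^{-1/2}\Lambda^{\frac12-\frac{3\delta}4}\log^{1/2}(2+\Lambda)\,[m]_\pm^{1/2}.
\end{aligned}
\]
Since $\delta>\frac23$, this is the bound for $L_\pm w_N$ in $(\ref{wd})$, for any $0<\gamma<\frac{3\delta}4-\frac12$.

Finally, set $w_N^\pm=\frac12(w_N\pm\partial_r\Delta^{-1}\partial_tw_N)$. For a free wave $h$ of frequency $N$, this expression equals $\frac12L_\pm\tilde h$, where $\tilde h=\Delta^{-1}h_t$ is a free wave whose energy norm is smaller by a factor $N$. So the same argument bounds $Nw_N^\pm$. $\Box$

\section{Scattering: Multiplier identities}
Let $u$ and $w$ be solutions of the equation in $(\ref{nlw})$ with $C_0^\infty$ data. Put $v=u-w$ and $\psi=rv$, and define
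\[
e_\pm=\frac{|L_\pm\psi|^2}{r^2},\qquad e_\omega=\frac{|\nabla_\omega v|^2}{r^2},\qquad\mu=|v|^{p+1},\qquad e=e_++e_-+e_\omega+\mu.
\]
When $v(t)$ is supported in $r<t$, its dilation energy is the nonnegative quantity
\begin{equation}
\EE(t)=\int\Big(\frac{t+r}4e_++\frac{t-r}4e_-+\frac t2e_\omega+\frac t{p+1}\mu\Big)dx.
\end{equation}
Since $\psi$ vanishes at $r=0$, the inequalities of Hardy and Sobolev give, for any $\rho>0$,
\begin{equation}\label{hardy}
\int_{r\le\rho}\Big(|\nabla_{t,x}v|^2+\frac{v^2}{r^2}\Big)dx+\|v\|_{L^6(r\le\rho)}^2\lesssim\int_{r\le\rho}e\,dx.
\end{equation}
Also $\psi^2\le\log\big(\frac t{t-r}\big)\int_0^t(t-r')|\partial_r\psi|^2dr'$ by Cauchy--Schwarz. Integrating in $r$ and $\omega$,
\begin{equation}\label{L2}
\int v^2dx\lesssim t\,\EE(t).
\end{equation}

\begin{theorem}\label{growth}
Suppose that $w$ satisfies $(\ref{hyp})$ with $\epsilon\le\epsilon_0(p,\delta)$, and that $v(t)$ is supported in $r<t$ for $1\le t\le2$. Then
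\begin{equation}
\sup_{1\le t\le2}\EE(t)\le(1+C\epsilon)\,\EE(1).
\end{equation}
Neither $\epsilon_0$ nor $C$ depends on the size of $v$.
\end{theorem}
\emph{Proof:} The function $\psi$ solves
\begin{equation}
L_+L_-\psi-r^{-2}\Delta_\omega\psi+rF(v)=-r\mathcal R,\qquad\mathcal R=F(v+w)-F(v)-F(w).
\end{equation}
Let $E_\pm$, $E_\omega$, $E_p$ be the integrals over $S^2$ of $\frac{r^2}2e_\pm$, $\frac{r^2}2e_\omega$, $\frac{r^2}{p+1}\mu$. Take $X=f_+L_++f_-L_-$, where $f_\pm$ depend on $(t,r)$. Multiplying by $X\psi$ and integrating over $S^2$,
\begin{equation}\label{id}
\begin{aligned}
L_-\big[f_+E_++f_-(E_\omega+E_p)\big]+L_+\big[f_-E_-+f_+(E_\omega+E_p)\big]+\mathcal D\\
=-\int_{S^2}r\mathcal R\,X\psi\,d\omega,
\end{aligned}
\end{equation}
where
\[
\begin{aligned}
\mathcal D={}&-(L_-f_+)E_+-(L_+f_-)E_-+\frac{f_+-f_-}r\big(2E_\omega+(p-1)E_p\big)\\
&-(L_+f_++L_-f_-)(E_\omega+E_p).
\end{aligned}
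\]
Let $\Sigma=\{1\le t\le2,\ r\le t\}$ and $d=t-r$. We integrate $(\ref{id})$ over a region $\Omega\subset\Sigma$, with two choices of $(X,\Omega)$.

\medskip
(a) Take $f_\pm=\frac{t\pm r}2$, so that $X=t\partial_t+r\partial_r$. The region $\Omega$ is the intersection of $\Sigma$ with one of the sets $\{t\le c\}$, $\{t+r\le c\}$, $\{t-r\le c\}$. Here $\mathcal D=(p-3)E_p\ge0$.

\medskip
(b) Take $f_+=-f_-=\chi(r)\frac r{r+\rho}$ and $\Omega=\Sigma$. Here $0<\rho\le\frac12$, and $\chi$ is smooth, equal to one on $[0,\frac12]$, and supported in $[0,\frac34]$. For $r\le\frac12$,
\[
\mathcal D\ge\frac\rho{(r+\rho)^2}(E_++E_-)+\frac2{r+\rho}(E_\omega+E_p).
\]
The boundary terms and the integral of $\mathcal D$ over $r\ge\frac12$ are $O(\sup_t\EE(t))$, because $d\ge\frac14$ on the support of $\chi$.

\medskip
In both cases $f_+=f_-$ at $r=0$, so there is no flux through the axis. Restrict all densities to $\Sigma$, and define the finite quantity
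\begin{equation}
Z=\sup_{1\le t\le2}\EE(t)+[\mu]_++[e_++d\,\mu]_-+\sup_{R\le1/2}\frac1R\iint_{r\le R}e\,dx\,dt+\iint\frac\mu r\,dx\,dt.
\end{equation}
Let $\mathcal I$ be the supremum of $|\iint_\Omega\mathcal R\,r^{-1}X\psi\,dx\,dt|$ over all the choices above. Choice (a) controls the first three terms of $Z$. Choice (b), with $\rho=R$ and with $\rho\to0$, controls the last two. Hence
\begin{equation}
\sup_{1\le t\le2}\EE(t)\le\EE(1)+\mathcal I,\qquad Z\lesssim\EE(1)+\mathcal I.
\end{equation}
We may assume $Z>0$, and the theorem will follow from
\begin{equation}\label{goal}
\mathcal I\lesssim\epsilon Z.
\end{equation}

All of our multipliers satisfy, uniformly on $\Sigma$,
\[
|f_+|\lesssim1,\qquad|f_-|\lesssim d,\qquad\frac{|Xr|}r+|\operatorname{div}_{t,x}X|\lesssim\frac1r.
\]
With $\nu=(e_++d\,e_-)^{1/2}$, it follows that $r^{-1}|X\psi|\lesssim e_+^{1/2}+d^{1/2}\nu\lesssim\nu$. By $(\ref{hardy})$ for $R\le\frac12$, and by $(\ref{L2})$ for $R=1,2$,
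\begin{equation}\label{bulk}
\iint_{r\le R}\big(\nu^2+\mu+R^{-2}v^2\big)\,dx\,dt\lesssim RZ\qquad(R\le2).
\end{equation}

\medskip
\noindent\emph{Terms of higher order in $w$.} Treating $|w|\le|v|$ and $|v|\le|w|$ separately,
\[
|\mathcal R-F'(v)w|\lesssim|v|^{p-2}w^2+|v||w|^{p-1}.
\]
Since $1\le p-2\le\frac{p+1}2$, $(\ref{wc})$ bounds the right side on $\mathcal A_R$ by a constant times $a_R^2R^{-1}(R^{-1}|v|+\mu^{1/2})$. By $(\ref{bulk})$, these terms contribute $O(\sum_Ra_R^2Z)=O(\epsilon^2Z)$ to $\mathcal I$.

\medskip
\noindent\emph{The term linear in $w$.} Write $w=\sum_{N\ge1}w_N$, where now $w_1=P_{\le1}w$. This piece also obeys $(\ref{wa})$. By $(\ref{split})$, almost everywhere,
\[
F'(v)w_N\frac{X\psi}r=\phi_N(v)w_N\frac{X\psi}r+w_NX(\Phi_N(v))+\frac{Xr}r\,v\Phi_N'(v)w_N.
\]
Integrate the middle term by parts over $\Omega$. By $(\ref{ampsum})$ and $(\ref{wa})$,
\[
\sum_N|w_N|\big(|\Phi_N(v)|+|v\Phi_N'(v)|\big)\lesssim\epsilon\mu.
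\]
The normal component of $X$ is $O(1)$ on time slices and on the cones $t+r=c$, and it is $O(d)$ on the cones $t-r=c$. So the boundary terms sum to $O(\epsilon Z)$. The terms containing $\operatorname{div}X$ or $Xr/r$ sum to $O(\epsilon\iint\mu/r)=O(\epsilon Z)$. What remains is bounded by a constant times
\begin{equation}\label{rest}
\sum_{N\ge1}\iint_\Sigma\Big(|\phi_N(v)||w_N|\big(e_+^{1/2}+d^{1/2}\nu\big)+|\Phi_N(v)|\big(|L_+w_N|+d|L_-w_N|\big)\Big)dx\,dt.
\end{equation}
The term $N=1$ is $O(\epsilon Z)$ by $(\ref{amp})$, $(\ref{wa})$, and $(\ref{bulk})$. For $N\ge2$ and $\frac1N<R\le2$, let $I_{N,R}$ be the contribution of $\mathcal A_R$ to the $N$-th integral. For $R=\frac1N$, let $I_{N,R}$ be the contribution of $r\le\frac1N$. As before, $\Lambda=NR$. We prove three bounds for $I_{N,R}$.

\medskip
\noindent\emph{Decay in $\Lambda$.} Let $\Lambda>1$. With all norms taken in $L^2(\Sigma\cap\mathcal A_R)$, $(\ref{amp})$ gives
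\[
\begin{aligned}
I_{N,R}\lesssim{}&N^{1-\alpha}\Big(\|\nu\|\,\|\mu^{1/2}w_N^+\|+\|\mu^{1/2}\|\,\|e_+^{1/2}w_N^-\|+\|\nu\|\,\|(d\,\mu)^{1/2}w_N^-\|\Big)\\
&+N^{-\alpha}\|\mu^{1/2}\|\Big(\|\mu^{1/2}L_+w_N\|+\|(d\,\mu)^{1/2}L_-w_N\|\Big).
\end{aligned}
\]
Each piece of $w$ is paired with a density whose flux through the corresponding cones is at most $Z$. Therefore $(\ref{wd})$ and $(\ref{bulk})$ give
\begin{equation}\label{b1}
I_{N,R}\lesssim\epsilon Z\Lambda^{-\gamma}.
\end{equation}

\medskip
\noindent\emph{Low frequencies.} Let $R\le\frac12$ and $N^\kappa\le Z$. By $(\ref{wa})$ and $(\ref{wb})$,
\[
\|w_N\|_{L^2_{t,x}(r\le R)}\lesssim\epsilon R^{3/2}N^{\kappa/2}\Lambda,\qquad\|\nabla_{t,x}w_N\|_{L^{p+1}_{t,x}(r\le R)}^{p+1}\lesssim\epsilon^{p+1}\Lambda^5N^{p+\kappa}.
\]
Also $|\phi_N|\lesssim N^2$ and $|\Phi_N(v)|\le|v|^p$. H\"older's inequality and $(\ref{bulk})$ then give
\begin{equation}\label{b2}
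I_{N,R}\lesssim\epsilon\Lambda^3N^{\kappa/2}Z^{1/2}+\epsilon(RZ)^{\frac p{p+1}}\big(\Lambda^5N^{p+\kappa}\big)^{\frac1{p+1}}\lesssim\epsilon Z\Lambda^3\Big(\frac{N^\kappa}Z\Big)^{\frac1{p+1}}.
\end{equation}

\medskip
\noindent\emph{High frequencies.} Let $R\le\frac12$ and $N^\kappa\ge Z$. Put $\theta=\min\{1,\frac{p-3}{5-p}\}$ and $\beta=p+1+\theta(5-p)$, so that $p+1<\beta\le2(p-1)$. By H\"older's inequality and $(\ref{hardy})$,
\[
\iint_{r\le R}|v|^\beta dx\,dt\lesssim\int_1^2\Big(\int_{r\le R}e\,dx\Big)^{1+2\theta}dt\lesssim RZ^{1+2\theta}.
\]
By $(\ref{split})$ and $(\ref{wa})$,
\[
|\phi_N(v)w_N|\lesssim\epsilon N^{1-\theta\kappa}|v|^{\beta/2},\qquad|\Phi_N(v)\nabla_{t,x}w_N|\lesssim\epsilon N^{1-2\theta\kappa}|v|^\beta.
\]
Together with $(\ref{bulk})$, this yields
\begin{equation}\label{b3}
I_{N,R}\lesssim\epsilon Z\Lambda\Big(\frac Z{N^\kappa}\Big)^\theta.
\end{equation}

\medskip
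We now sum. If $R\ge1$, then $\Lambda\ge N$, and $(\ref{b1})$ is summable in $N$. If $R\le\frac12$, take a weighted geometric mean of $(\ref{b1})$ and either $(\ref{b2})$ or $(\ref{b3})$, with most of the weight on $(\ref{b1})$. When $\Lambda=1$, use $(\ref{b2})$ or $(\ref{b3})$ alone. For some $c>0$ this gives
\[
I_{N,R}\lesssim\epsilon Z\,\Lambda^{-c}\min\Big\{\frac{N^\kappa}Z,\frac Z{N^\kappa}\Big\}^c.
\]
The sum over dyadic $N$ and $\Lambda\ge1$ is $O(\epsilon Z)$, with a constant independent of $Z$. Thus $(\ref{rest})$ is $O(\epsilon Z)$, which proves $(\ref{goal})$. $\Box$

\section{Global well-posedness and scattering}
Iterating Theorem \ref{growth} lets $\EE$ grow like a small power of $t$. Because $p>3$, this is slow enough for scattering.

\begin{theorem}\label{spacetime}
Let $u$ and $w$ be solutions with $C_0^\infty$ data at $t=1$, and suppose that these data agree for $r\ge\frac12$. If $w$ satisfies $(\ref{hyp})$ with $\epsilon\le\epsilon_1(p,\delta)$, then
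\begin{equation}
\|u\|_{L^q_{t,x}([1,\infty)\times\R^3)}\lesssim(1+\EE(1))^C.
\end{equation}
\end{theorem}
\emph{Proof:} Since $\|w\|_{L^q_{t,x}}\lesssim\epsilon$, it suffices to estimate $v$, which is supported in $r\le t-\frac12$. The hypothesis $(\ref{hyp})$ is scale invariant, and scaling multiplies $\EE$ by a constant. So Theorem \ref{growth} applies on each interval $[2^k,2^{k+1}]$, $k\geq0$, and
\begin{equation}\label{slow}
\EE(t)\le Bt^{C\epsilon}\qquad(t\ge1),\qquad B=2+2\EE(1).
\end{equation}

We claim that
\begin{equation}\label{decay}
\|\nabla_{t,x}v(t)\|_{L^2}^2\lesssim\EE(t),\qquad\int|v|^{p+1}dx\lesssim\frac{\EE(t)}t,\qquad\int v^6dx\lesssim\frac{\EE(t)^3}{t^2}.
\end{equation}
The first bound follows from $(\ref{hardy})$ and $t-r\ge\frac12$, and the second from the definition of $\EE$. In the third, $(\ref{hardy})$ handles the region $r\le t/2$. On $[t/2,t]\times S^2$ we use
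\[
\|\psi\|_{L^6(S^2)}^6\lesssim\|\psi\|_{H^1(S^2)}^2\|\psi\|_{L^4(S^2)}^4,\qquad\sup_r\|\psi\|_{L^4(S^2)}^4\lesssim\iint|\psi|^3|\partial_r\psi|\,dr\,d\omega.
\]
Together with $(\ref{L2})$, these give
\[
\iint\psi^6dr\,d\omega\lesssim\Big(\int\|\psi\|_{H^1(S^2)}^2dr\Big)^2\iint|\partial_r\psi|^2dr\,d\omega\lesssim t^2\EE(t)^3.
\]
Since $v^6dx=r^{-4}\psi^6dr\,d\omega$, this proves $(\ref{decay})$.

Suppose first that $p\le4$. Then $q=(1-\theta)(p+1)+6\theta$ with $\theta=\frac{p-3}{5-p}\in(0,1]$. By $(\ref{slow})$ and $(\ref{decay})$,
\[
\int|v|^qdx\lesssim B^3t^{3C\epsilon-1-\theta},
\]
which is integrable on $[1,\infty)$ when $\epsilon$ is small.

Now suppose that $p>4$. Fix $T\geq 1$, and let $I=[T,2T]$ and $E=B(2T)^{C\epsilon}$. By $(\ref{decay})$, $\|v\|_{L^6_{t,x}(I)}^6\lesssim E^3/T$. The pair
\[
(a,b)=\Big(\frac{2(4p-15)}{p-3},\frac{2(4p-15)}{p-4}\Big)
\]
is wave admissible at regularity $\dot H^1$, as is $(8,8)$. On any interval $J\subset I$, H\"older's inequality gives
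\[
\|F(u)-F(w)\|_{L^1_tL^2_x}\lesssim\|v\|_{L^6_{t,x}}^{15-3p}\|v\|_{L^a_tL^b_x}^{4p-15}+\|v\|_{L^\infty_tL^6_x}\|w\|_{L_t^{p-1}L_x^{3(p-1)}}^{p-1}.
\]
So by Strichartz estimates, on $J$,
\[
\|v\|_{L^8_{t,x}}+\|v\|_{L^a_tL^b_x}\lesssim E^{1/2}+\|v\|_{L^6_{t,x}}^{15-3p}\|v\|_{L^a_tL^b_x}^{4p-15}.
\]
Divide $I$ into intervals on which $\|v\|_{L^6_{t,x}}^{15-3p}E^{2p-8}$ is at most a small constant. The number of intervals is polynomial in $E$. On each one, a continuity argument bounds the left side by $O(E^{1/2})$. Hence $\|v\|_{L^8_{t,x}(I)}$ is bounded by a power of $E$, and
\[
\int_I\int|v|^q\le\Big(\int_I\int v^6\Big)^{5-p}\Big(\int_I\int v^8\Big)^{p-4}\lesssim E^{C(p)}T^{-(5-p)}.
\]
For small $\epsilon$, this is summable over dyadic $T\ge1$. $\Box$

\begin{theorem}\label{scatter}
Let $f\in\HH^{\delta_1}$, where $\max\{\frac23,\alpha\}<\delta_1\le1$. Then the solution of $(\ref{nlw})$ is global, lies in $L^q_{t,x}(\R\times\R^3)$, and scatters.
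\end{theorem}
\emph{Proof:} Fix $\delta$ with $\max\{\frac23,\alpha\}<\delta<\delta_1$. Let $f_n\in C_0^\infty$ be obtained from $f$ by a radial mollifier at scale $1/n$, followed by a smooth radial cutoff at scale $n$. These operations commute with rotations, are uniformly bounded on $\HH$, and converge strongly to the identity. Hence
\[
\|(f-f_n)\circ O-(f-f_n)\|_{\HH}\lesssim\min\big\{\|f-f_n\|_{\HH},\ |O-I|^{\delta_1}\|f\|_{\HH^{\delta_1}}\big\},
\]
and $f_n\to f$ in $\HH^\delta$.

Choose $n_0$ so that $\|f_n-f_{n_0}\|_{\HH^\delta}$ is at most a small multiple of $\epsilon_1$ for all $n\ge n_0$. Let $u_n$ and $w^{(n)}$ be the solutions with data $f_n$ and $f_n-f_{n_0}$. The equation is rotation invariant, so by Theorem \ref{local}(ii), $w^{(n)}$ satisfies $(\ref{hyp})$ with $\epsilon=\epsilon_1$.

The data of $u_n-w^{(n)}$ are $f_{n_0}$, independently of $n$. Rescale so that they are supported in $r\le\frac12$, and move the initial time to $t=1$. Theorem \ref{spacetime} and time reversal then bound $\|u_n\|_{L^q_{t,x}}$ uniformly in $n$. Now apply Theorem \ref{local}(i). $\Box$\medskip

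\noindent\textbf{Remark:} The same proof allows one to add to $f$ any compactly supported element of $H^1\times L^2$, with no further angular regularity, by placing it in the data of $v$.

\section{Uniform bounds}
It remains to prove $(\ref{unif})$. As in \cite{D2}, we use concentration compactness. The following standard statement combines the profile decomposition of Bahouri and G\'erard \cite{BG}, at regularity $s_c$ (see \cite{FV}), with the perturbation lemma for $(\ref{nlw})$. See \cite{Sh1} and Sections 2 and 3 of \cite{DLMM}.

\begin{theorem}[Profile decomposition]\label{profile}
Let $f_n$ be bounded in $\HH$, and let $h_n$ and $u_n$ be the free and nonlinear solutions with data $f_n$. After passing to a subsequence, there are free waves $h^j$ and parameters $(\lambda_n^j,t_n^j,x_n^j)$ with the following properties. For each $j$,
\begin{equation}\label{weak}
(\lambda_n^j)^\alpha h_n(t_n^j+\lambda_n^jt,\ x_n^j+\lambda_n^jx)\rightharpoonup h^j,
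\end{equation}
in the sense that the Cauchy data converge weakly in $\HH$, and $\tau_n^j=-t_n^j/\lambda_n^j$ tends to a limit $\tau^j\in[-\infty,\infty]$. Let $U^j$ be the maximal nonlinear solution with $\|\vec U^j(\tau_n^j)-\vec h^j(\tau_n^j)\|_{\HH}\to0$. If every $U^j$ is global and lies in $L^q_{t,x}$, then $\limsup_n\|u_n\|_{L^q_{t,x}}<\infty$.
\end{theorem}

Suppose that $\|f_n\|_{\HH^\delta}\le A$ and $\|u_n\|_{L^q_{t,x}}\to\infty$. We may assume $\delta<1$. Apply Theorem \ref{profile}, and fix $j$ with $h^j\ne0$.

Theorem \ref{wthm} is a linear statement and does not require $\epsilon$ to be small. So $(\ref{wc})$ gives $|h_n(t,x)|\lesssim A|x|^{-\alpha}$. The left side of $(\ref{weak})$ is therefore $O(A|x+x_n^j/\lambda_n^j|^{-\alpha})$. Since $h^j\ne0$, the sequence $x_n^j/\lambda_n^j$ is bounded. After passing to a subsequence and translating $h^j$, we may take $x_n^j=0$. Rotations then commute with the transformations in $(\ref{weak})$, and weak lower semicontinuity gives $\|\vec h^j(t)\|_{\HH^\delta}\lesssim A$ for all $t$.

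If $\tau^j$ is finite, then $\vec U^j(\tau^j)=\vec h^j(\tau^j)\in\HH^\delta$. If $\tau^j=-\infty$, then $U^j$ is constructed by contraction on a half line $(-\infty,-T]$ on which the Strichartz norms of $h^j$ are small. On the same half line, the same contraction constructs $U^j\circ O$ from $h^j\circ O$. Its difference estimate gives
\[
\|\vec U^j(-T)\circ O-\vec U^j(-T)\|_{\HH}\lesssim\|\vec h^j(0)\circ O-\vec h^j(0)\|_{\HH},
\]
so $\vec U^j(-T)\in\HH^\delta$. The case $\tau^j=+\infty$ is symmetric.

In every case, Theorem \ref{scatter} shows that $U^j$ is global and lies in $L^q_{t,x}$. Theorem \ref{profile} now contradicts $\|u_n\|_{L^q_{t,x}}\to\infty$. This proves $(\ref{unif})$ and completes the proof of Theorem \ref{main}. $\Box$

\end{document}
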